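\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb{T}^N}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\cof}{cof}
\allowdisplaybreaks

\title{Global existence with large data for incompressible Hookean elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
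We study incompressible Hookean elastodynamics, the inviscid case of the viscoelastic system of Oldroyd--B type, on the torus of dimension $N\geq2$. Every initial datum of finite energy has a global weak solution which is continuous in the energy space and satisfies all the constraints on the deformation tensor, including $\det F=1$. Its energy equals the initial energy outside one arbitrarily short time interval, on which the excess is arbitrarily small. Smooth data have infinitely many global solutions with continuous velocity and strain. For a dense set of data there are infinitely many global solutions which conserve energy exactly, and infinitely many which dissipate it. The proof combines a regularization by stresses of small mass with a convex integration scheme driven by the fourth order interaction of two shear waves.
\end{abstract}

\section{Introduction}
The motion of an incompressible Hookean material on $\T=\mathbb{R}^N/\mathbb{Z}^N$, $N\geq2$, is governed by
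\begin{equation}\label{E}
\left\{\begin{array}{l}
\nabla\cdot v=0,\\
v_t+\nabla\cdot(v\otimes v-FF^\top)+\nabla p=0,\\
\partial_tF_j+\nabla\cdot(F_j\otimes v-v\otimes F_j)=0,\quad 1\leq j\leq N,\\
(v,F)(0,x)=(v_0,F_0)(x).
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the deformation tensor $F$, whose columns are the $F_j$. The third line is the conservative form of $F_t+v\cdot\nabla F=\nabla vF$. Adding $\mu\Delta v$ to the right side of the second line gives the viscoelastic system of \cite{LLZ,LeiLZ,ZF}.

Our notation is
$$
(\nabla v)_{ij}=\partial_jv_i,\quad(\nabla\cdot F)_i=\partial_jF_{ij},\quad Dv=\tfrac12(\nabla v+\nabla v^\top),\quad U=(v,F).
$$
Vectors and matrices carry the Euclidean norm, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. The energy is $\cE(U)=\frac12\|U\|_2^2$, and $\cE_0=\cE(U_0)$.

For $\mu>0$, small global solutions were found by Lin, Liu and Zhang \cite{LLZ} and by Lei, Liu and Zhou \cite{LeiLZ}. Zhang and Fang \cite{ZF} and Qian \cite{Qian} reached the critical Besov spaces; see \cite{HL,WXYY} for later work. The paper \cite{ZF}, which is our starting point, singles out two open directions: large data, and the two--dimensional problem without viscosity. For $\mu=0$ and small data, global existence is due to Ebin \cite{Ebin} and Sideris and Thomases \cite{ST} in $\mathbb{R}^3$, and to Lei \cite{Lei} and Wang \cite{Wang} in $\mathbb{R}^2$. Zhang and Zhou \cite{ZZ} obtained it in critical spaces. For large data there are local results \cite{AK,HZ}. To our knowledge no global weak solutions of (\ref{E}) were known for general data, even for smooth data in two dimensions. This is a basic case of the existence problem in nonlinear elastodynamics \cite{Ball}, and it is the subject of this paper.

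We impose the usual constraints \cite{LeiLZ,ZF}:
\begin{equation}\label{con}
\nabla\cdot v=0,\quad\det F=1,\quad\nabla\cdot F^\top=0,\quad\nabla\cdot(F_j\otimes F_k-F_k\otimes F_j)=0.
\end{equation}
For smooth fields they say that $F$ is locally the gradient of a volume preserving deformation.

\begin{defn}
Let $\cH$ be the closed subset of $L^2(\T)$ formed by the pairs $U$ satisfying (\ref{con}). A \emph{global weak solution} is a function $U\in C([0,\infty);\cH)$ which satisfies (\ref{E}) in the sense of distributions.
\end{defn}

Our main results are the following.

\begin{thm}[Finite energy data]\label{T1}
Let $U_0\in\cH$ and $\varepsilon>0$. There are a global weak solution $U$ and an interval $I_0$ of length at most $\varepsilon$ such that
$$
\cE(U(t))=\cE_0\ \text{ for }t\notin I_0,\qquad\cE_0\leq\cE(U(t))\leq\cE_0+\varepsilon\ \text{ for }t\in I_0.
$$
\end{thm}

\begin{thm}[Smooth data]\label{T2}
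Let $U_0\in\cH$ be smooth and $\varepsilon>0$. There are infinitely many global weak solutions which are continuous on $[0,\infty)\times\T$ and satisfy $\cE_0\leq\cE(U(t))\leq\cE_0+\varepsilon$ for all $t$. Each of them is generated by volume preserving diffeomorphisms $\Psi_t$, of class $C^1$ in $(t,x)$:
\begin{equation}\label{flow}
\Psi_0=\mathrm{id},\qquad\partial_t\Psi=v\circ\Psi,\qquad F\circ\Psi=\nabla\Psi\,F_0.
\end{equation}
\end{thm}

\begin{thm}[Non-uniqueness and dissipation]\label{T3}
For $U_0$ in a dense subset of $\cH$ there are infinitely many global weak solutions with $\cE(U(t))\equiv\cE_0$, and infinitely many with strictly decreasing energy.
\end{thm}

\begin{rem}
The interval $I_0$ is used only if a solution with $Dv\in L^1_tL^\infty_x$ cannot be continued in that class. We do not know whether the excess on $I_0$ can be removed for all data. Some excess is necessary in Theorem \ref{T2}: since the means of $v$ and $F$ are conserved, the rest state is the only solution with $U_0=(0,\Id)$ and $\cE\leq\cE_0$. We do not address the global regularity of large smooth solutions, with or without viscosity.
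\end{rem}

The proof has two parts. First, we add to the momentum equation a stress of total mass $\delta$ which dissipates energy at the rate $\delta\|Dv\|_\infty$. This bounds the one quantity needed for the compactness of $F$, and gives global approximate solutions. As $\delta\to0$, either these converge to an exact solution, or they dissipate much more than $\delta$.

Second, we remove the added stress by convex integration, at an energy cost $O(\delta)$. Here $\det F=1$ is an obstacle. There is no wave vector $k$ with $F^\top k=0$, so every plane oscillation is a travelling shear wave, and its mean kinetic and elastic stresses cancel exactly. The usual quadratic mechanism therefore produces nothing. We show that two shear waves of amplitude $a$, with wave vectors at an angle $\pi/3$, produce a mean stress of size $a^4$ which has rank one.

Convex integration was applied to compressible elastic systems by Mao and Qu \cite{MQ1,MQ2}, and to a hypoviscous version of the three--dimensional Eulerian system by Chen and Liu \cite{CL}. These works prove non-uniqueness, and do not treat the Cauchy problem (\ref{E})--(\ref{con}). We perturb by volume preserving diffeomorphisms, so that the transport equation stays exact. This idea comes from the work on ideal MHD of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}, developed by Giardi and Sz\'ekelyhidi \cite{GS}. The successive addition of rank one pieces goes back to Nash \cite{Nash}, and we use a temporal corrector as in Cheskidov and Luo \cite{ChL}.

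It is useful to compare with the Euler equations. De Lellis and Sz\'ekelyhidi constructed non-unique admissible solutions \cite{DS1} and continuous dissipative solutions \cite{DS2}. Wiedemann \cite{W} obtained weak solutions for all $L^2$ data, with an initial jump of the energy. Sz\'ekelyhidi and Wiedemann \cite{SW} obtained admissible solutions for a dense set of data, and Demmel and Wiedemann \cite{DW} recently did so for all data. The passage to Theorem \ref{T3} follows the scheme of \cite{DS1,SW}.

Section \ref{S2} contains the kinematics and a compactness lemma. Section \ref{S3} sets up a calculus for oscillating diffeomorphisms, and Section \ref{S4} computes the interaction of two waves. In Section \ref{S5} we remove a stress on a bounded time interval. The theorems are proved in Section \ref{S6}.

\section{Basic mechanics of incompressible elasticity}\label{S2}
Let $\PP$ be the projection onto divergence free fields of mean zero, and put
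$$
Q(U)=v\otimes v-FF^\top,\quad\cN(U)=\PP\big(v_t+\nabla\cdot Q(U)\big),\quad\cR f=2D\Delta^{-1}\PP f.
$$
Thus $\cR f$ is symmetric and $\nabla\cdot\cR f=\PP f$. For a smooth family of diffeomorphisms $\Phi_t$ with $\det\nabla\Phi=1$, define
$$
\Phi_*U=\big((\partial_t\Phi+\nabla\Phi\,v)\circ\Phi^{-1},\ (\nabla\Phi\,F)\circ\Phi^{-1}\big).
$$
We call $\Phi$ a \emph{modification} in a bounded open interval $I$ if $\Phi_t=\mathrm{id}$ outside a compact subset of $I$ and $\int(\Phi_t(x)-x)dx=0$. Compositions of modifications are modifications. So is the time one flow, taken at each fixed $t$, of a field $\xi=\PP\xi\in C_c^\infty(I\times\T)$.

\begin{lem}\label{L21}
If $U$ is continuous with values in $\cH$ and satisfies $(\ref{E})_3$, then the same holds for $\Phi_*U$. A modification does not change the mean of $v$.
\end{lem}
\begin{proof}
Put $V_0=\partial_t+v\cdot\nabla$ and $V_j=F_j\cdot\nabla$. Apart from $\det F=1$, which is clearly preserved, (\ref{con}) and $(\ref{E})_3$ say that $\iint df(V_i)=\iint d\alpha(V_i,V_j)=0$ for all test functions $f$ and test one--forms $\alpha$ on space--time. These conditions are invariant under the volume preserving map $(t,x)\mapsto(t,\Phi_t(x))$. The mean of $v$ changes by $\int V_0(\Phi-x)dx=0$.
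\end{proof}

Fix $U_0\in\cH$. For $T\leq\infty$, let $\cV_T$ be the set of divergence free $v\in L^\infty(0,T;L^2)$ with $\int_0^T\|Dv\|_\infty dt<\infty$.

\begin{lem}\label{L22}
Each $v\in\cV_T$ has a unique flow $\Psi$, which is volume preserving and bi-Lipschitz. The field $F[v]=(\nabla\Psi\,F_0)\circ\Psi^{-1}$ is continuous in time with values in $L^2$, satisfies (\ref{con}) and $(\ref{E})_3$, and
\begin{equation}\label{Fen}
\frac{d}{dt}\,\frac12\|F[v]\|_2^2=\int F[v]F[v]^\top:Dv\,dx.
\end{equation}
Let $v^k\in\cV_T$ with $\int_0^T\|Dv^k\|_\infty dt$ bounded. If $v^k-v\to0$ in $L^1(0,T;L^2)$, then $F[v^k](t)\rightharpoonup F[v](t)$ for each $t$. If $v^k-v\to0$ in $L^1(0,T;H^1)$, then $F[v^k]\to F[v]$ in $L^2$ uniformly in $t$.
\end{lem}
\begin{proof}
By Korn's inequality, $v\in L^1_{loc}W^{1,p}$ for every $p<\infty$. On $\mathbb{R}^N$ we have
$$|(v(x)-v(x'))\cdot(x-x')|\leq\|Dv\|_\infty|x-x'|^2.$$
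So the flow exists, is unique, and has bi-Lipschitz constant at most $\exp\int\|Dv\|_\infty$. Also $|\Psi^k-\Psi|\leq C\int_0^t|v^k-v|\circ\Psi^k$. Taking smooth $v^k$ first, we see that $\Psi$ preserves volume. In general we get $\Psi^k\to\Psi$ in $L^\infty_tL^2_x$, hence uniformly. Thus $\nabla\Psi^k_t\rightharpoonup\nabla\Psi_t$ weakly--$*$ in $L^\infty$, which gives the weak convergence of $F[v^k](t)$.

The chain rule gives $\partial_t\nabla\Psi=(\nabla v\circ\Psi)\nabla\Psi$. This proves (\ref{Fen}) and the continuity in time, and shows that $\{\nabla\Psi_tF_0\}_t$ is precompact in $L^2$. By Duhamel's formula,
$$
\sup_t|\nabla\Psi^k-\nabla\Psi|\leq C\int_0^T|\nabla v^k\circ\Psi^k-\nabla v\circ\Psi|\,dt.
$$
If $v^k-v\to0$ in $L^1H^1$, the right side tends to zero in $L^2$, while the left side is bounded. The strong convergence follows. For smooth $v$ we have $(v,F[v])=\Psi_*(0,F_0)$, so (\ref{con}) and $(\ref{E})_3$ follow from Lemma \ref{L21} and approximation.
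\end{proof}

\begin{defn}
Let $\gamma(t)\geq0$ be bounded. A \emph{$\gamma$--solution} on $[0,T]$ is a function $U=(v,F[v])$, continuous with values in $\cH$, such that $v\in\cV_T$, $U(0)=U_0$ and
$$
v_t+\PP\nabla\cdot(Q(U)-\sigma)=0,\qquad\cE(U(t))+\int_0^t\gamma\|Dv\|_\infty=\cE_0.
$$
Here $\sigma(t)$ is a symmetric matrix valued measure of mass $\|\sigma(t)\|\leq\gamma(t)$.
\end{defn}

These solutions can be concatenated. A $0$--solution solves (\ref{E}) and conserves energy.

\begin{lem}\label{L23}
Let $T<\infty$, and let $P_k$ be either $\PP$ or its truncation to frequencies at most $k$. Let $U^k=(v^k,F[v^k])\in C([0,T];\cH)$, with $v^k(0)\to v_0$ in $L^2$ and $\int_0^T\|Dv^k\|_\infty$ bounded. Suppose that $v^k_t+P_k\nabla\cdot(Q(U^k)-\sigma^k)=0$ with $\sigma^k$ symmetric, and that uniformly in $t$
$$
\|\sigma^k(t)\|\leq\gamma(t)+o(1),\qquad\cE(U^k(t))+\int_0^t\gamma\|Dv^k\|_\infty\leq\cE_0+o(1).
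$$
Then a subsequence converges in $L^2$, for every $t$, to a $\gamma$--solution.
\end{lem}
\begin{proof}
The $U^k$ are bounded in $L^2$ and equi-Lipschitz in time with values in $H^{-N-1}$. Along a subsequence, $U^k(t)\rightharpoonup U(t)$ for all $t$, and $U$ is weakly continuous. By Fatou's lemma $m=\|Dv\|_\infty$ is integrable. Since $v^k$ is bounded in $L^1H^1$, it converges strongly in $L^2_{t,x}$. Lemma \ref{L22} gives $F=F[v]$.

Put $\Theta(t)=\limsup\frac12\|U^k(t)-U(t)\|_2^2$. The energy inequality gives
\begin{equation}\label{def}
\Theta(t)+\cE(U(t))+\int_0^t\gamma m\leq\cE_0.
\end{equation}
The limit satisfies $v_t+\PP\nabla\cdot(Q(U)-\sigma)=0$, where $\sigma$ is a weak limit of $\sigma^k+(F^k-F)(F^k-F)^\top$. Hence $\|\sigma(t)\|\leq\gamma+2\Theta$ for almost every $t$. Test this equation with a double spatial mollification of $v$, whose symmetric gradient is bounded by $m$. Removing the mollification and adding (\ref{Fen}), we find
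$$
|\cE(U(t))-\cE(U(s))|\leq\int_s^t(\gamma+2\Theta)m.
$$
So $U$ is strongly continuous, and (\ref{def}) gives $\Theta(t)\leq2\int_0^t\Theta m$. By Gronwall's inequality $\Theta=0$, and then equality holds in (\ref{def}).
\end{proof}

\section{Oscillating diffeomorphisms}\label{S3}
In this section and in Section \ref{S51}, $v$ is smooth and divergence free on $\bar I\times\T$, and $F$ is an arbitrary smooth matrix field. No equation is assumed.

Fix a coordinate ball $B\subset\T$ and independent unit vectors $k_1,k_2$. Let $J$ be the antisymmetric matrix which rotates their plane by a right angle and vanishes on its orthogonal complement. A function of $y\in\mathbb{R}^N$ is called \emph{periodic} if it is a $2\pi$--periodic function of $\theta_1=k_1\cdot y$ and $\theta_2=k_2\cdot y$. Its mean is denoted by $\langle\cdot\rangle$.

All objects may depend on a parameter $\tau\to0$, and bounds are uniform in $\tau$. A function $f(t,x)$ is \emph{slow} if all $\partial_x^\alpha(\tau\partial_t)^lf$ are bounded. Fix a slow vector field $c$. A \emph{symbol} is a smooth function $P(t,x,y)$, periodic in $y$ and independent of $y$ for $x$ outside a fixed compact subset of $B$, which remains bounded under every finite product of the operators
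$$
\partial_y,\qquad\tau\partial_x,\qquad Z=\tau\partial_t+\tau^{-1}c\cdot\nabla_y.
$$
The symbols form an algebra $\cS$ containing the slow functions. We write $[P](t,x)=P(t,x,x/\tau^2)$. Then
\begin{equation}\label{calc}
\tau^2\partial_x[P]\in[\partial_yP]+\tau[\cS],\qquad\tau(\partial_t+c\cdot\nabla)[P]\in[\cS].
\end{equation}
Our symbols will be built from the variables
\begin{equation}\label{yj}
y_j=y-\tau^{-2}\int_{j\tau}^tc(t',x)\,dt',\qquad|t-j\tau|\leq\tau.
\end{equation}
We have $Zy_j=0$, and $\tau\partial_xy_j$ is slow in this range of $t$. So a smooth function of $y_j$ and of slow quantities is a symbol, provided it is periodic in $y_j$ and supported in this range of $t$ and in a compact subset of $B$.

For vector fields we write $f\sim f'$ if $\cR(f-f')\to0$ uniformly as $\tau\to0$.

\begin{lem}\label{L31}
For symbols $P$ of the appropriate type, $\tau[P]\sim0$ and $\nabla\cdot(\tau[P])\sim0$. Also $[P]-\langle P\rangle\to0$ in $H^{-1}$, uniformly in $t$. If $K$ is a matrix symbol with $\langle K\rangle=0$ and $\nabla_y\cdot K=0$, then $\nabla\cdot[K]\sim0$.
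\end{lem}
\begin{proof}
The operators $\cR$ and $\cR\nabla\cdot$ are bounded on $C^{1/4}$, and $\|\tau[P]\|_{C^{1/4}}\leq C\tau^{1/2}$. The operator $\Delta_y^{-1}$ preserves the symbols of mean zero, so (\ref{calc}) gives $[P]-\langle P\rangle\in\tau^2\nabla\cdot[\cS]+\tau[\cS]$. Finally, $M=\Delta_y^{-1}K$ satisfies $\nabla_y\cdot M=0$. Hence
$$
[K_{ij}]\in\tau^2\partial_{x_l}[\partial_{y_l}M_{ij}-\partial_{y_j}M_{il}]+\tau[\cS].
$$
The first term is divergence free, by antisymmetry in $j$ and $l$.
\end{proof}

For a map $\phi$ of the variable $y$, write $\phi_*w=(\nabla\phi\,w)\circ\phi^{-1}$ for vectors $w$ and for the columns of $F$. For symmetric matrices write $\phi_\#A=(\nabla\phi\,A\nabla\phi^\top)\circ\phi^{-1}$.

\begin{lem}\label{L32}
Let $U$ be slow, and let $H$ be a scalar symbol supported in a fixed compact subset of $I\times B$. Let $\Phi$ be the time one flow of $\xi=\tau^4J\nabla[H]$. Let $\phi(t,x,\cdot)$ be the time one flow of $J\nabla_yH$ in the variable $y$. Put $U'=\Phi_*U$ and $A=(v-c)\otimes(v-c)-FF^\top$. Then, modulo $\tau[\cS]$,
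\begin{equation}\label{lead}
\nabla\Phi=[\nabla_y\phi],\qquad v'-c=[\phi_*(v-c)],\qquad F'=[\phi_*F].
\end{equation}
Moreover $\|\Phi-\mathrm{id}\|_\infty+\|v'-v\|_{H^{-1}}\leq C\tau^2$, and
\begin{equation}\label{res}
\cN(U')-\cN(U)\sim\nabla\cdot[\phi_\#A-A].
\end{equation}
\end{lem}
\begin{proof}
If $P,Y\in\cS$, then
\begin{equation}\label{comp}
P(t,x+\tau^2Y,y+Y)\in P(t,x,y+Y)+\tau\cS\subset\cS.
\end{equation}
This follows from the chain rule and Taylor's formula. The only extra term arises when $Z$ is applied, and it contains the factor $\tau^{-1}(c(t,x)-c(t,x+\tau^2Y))\in\tau\cS$.

Write $\xi=\tau^2[\Xi]$ with $\Xi\in J\nabla_yH+\tau\cS$. For $|r|\leq1$ the flow of $\xi$ is $\Phi^r=x+\tau^2[Y^r]$, where
$$
\partial_rY^r=\Xi(t,x+\tau^2Y^r,y+Y^r),\qquad Y^0=0.
$$
Apply products of $\partial_y$, $\tau\partial_x$ and $Z$ to this equation. Induction on their length and Gronwall's inequality give $Y^r\in\cS$. In the same way, (\ref{comp}) gives $y+Y^r-\phi^r\in\tau\cS$, where $\phi^r$ is the flow of $J\nabla_yH$. By (\ref{calc}),
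$$\partial_t\Phi+\nabla\Phi\,v\in c+[\nabla_y\phi](v-c)+\tau[\cS].$$
Composing with $\Phi^{-1}$ and using (\ref{comp}), we obtain (\ref{lead}).

The velocity $v^r$ of $\Phi^r_*U$ belongs to $[\cS]$ and satisfies
$$
\partial_rv^r=\xi_t+v^r\cdot\nabla\xi-\xi\cdot\nabla v^r=\nabla\cdot\big(\tau^4\partial_t[H]J+\xi\otimes v^r-v^r\otimes\xi\big).
$$
Therefore $W=v'-v=\tau^2\nabla\cdot[\Omega]$ with $\Omega\in\cS$. This gives the $H^{-1}$ bound. By (\ref{lead}),
$$
Q(U')-Q(U)\in[\phi_\#A-A]+W\otimes c+c\otimes W+\tau[\cS].
$$
Finally,
$$
W_t+\nabla\cdot(W\otimes c+c\otimes W)=(\partial_t+c\cdot\nabla)W+W\,\nabla\cdot c+W\cdot\nabla c.
$$
The right side is $\nabla\cdot(\tau^2(\partial_t+c\cdot\nabla)[\Omega])$ plus terms of the form $\tau^2\partial c\,\partial[\Omega]$. By (\ref{calc}) and the product rule it lies in $\nabla\cdot(\tau[\cS])+\tau[\cS]$. Lemma \ref{L31} gives (\ref{res}).
\end{proof}

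\section{A model with constant coefficients}\label{S4}
Let $b,n$ be orthonormal vectors, and take
\begin{equation}\label{kk}
k_1=\tfrac{\sqrt3}{2}b+\tfrac12n,\qquad k_2=\tfrac{\sqrt3}{2}b-\tfrac12n.
\end{equation}
In this section all derivatives are taken in $y$.

\begin{prop}\label{P41}
There is a periodic function $H_a(y)$, polynomial in $a$ and with $H_0=0$, with the following property. Let $\phi$ be the time one flow of $J\nabla H_a$. If $A$ is a constant symmetric matrix with
\begin{equation}\label{disp}
Ak_1\cdot k_2=q,\qquad Ak_1\cdot k_1=Ak_2\cdot k_2=\tfrac3{16}a^2q,
\end{equation}
then
\begin{equation}\label{cell}
\phi_\#A-A=\tfrac3{32}qa^4\,b\otimes b-q\pi_a\Id+qa^5E_a+K,
\end{equation}
where $\langle K\rangle=0$ and $\nabla\cdot K=0$. The scalar $\pi_a$ and the symmetric matrix $E_a$ are periodic, smooth in $(a,y)$ and independent of $A$, and $\pi_0=0$.
\end{prop}
\begin{proof}
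We work in the plane of $b$ and $n$, and $\det$ and $\cof$ refer to $2\times2$ matrices. In particular $\cof$ is linear. Put $k^\perp=Jk$ and $s=k_1^\perp\cdot k_2$, so that $s^2=\frac34$. Let
$$
\kappa=\tfrac3{16},\quad L_0=2\partial_{\theta_1}\partial_{\theta_2},\quad L_2=\kappa(\partial_{\theta_1}^2+\partial_{\theta_2}^2),\quad L=L_0+a^2L_2.
$$
Then $A:\nabla^2=qL$ on periodic functions. We first solve
\begin{equation}\label{lag}
\nabla\cdot Y+\det\nabla Y=O(a^5),\qquad LY+\nabla p+(\cof\nabla Y)\nabla p=O(a^5)
\end{equation}
with $Y=\sum_{j=1}^4a^jY_j$ and $p=\sum_{j=2}^4a^jp_j$. The $Y_j$ will be odd trigonometric polynomials, and the $p_j$ even ones of mean zero.

At order $j$ the system reads $\nabla\cdot Y_j=d_j$, $L_0Y_j+\nabla p_j=f_j$, with right sides determined by the lower orders. These have mean zero, because $\det$ is a null Lagrangian and $f_j$ is odd. On a Fourier mode $(m_1,m_2)$ in $\theta$ with $m_1m_2\neq0$ the system is uniquely solvable. On a mode $(m,0)$, $m\neq0$, it is solvable if and only if $k_1^\perp\cdot\hat f_j(m,0)=0$. The same holds for $(0,m)$ with $k_2^\perp$. In all cases $\Delta p_j=\nabla\cdot f_j-L_0d_j$.

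\emph{An interaction formula.} For $m=1,2$, let
$$
u^m=\frac{s^2}2\sum_\pm\frac{\cos(m\theta_1\pm\theta_2)}{m^2\pm m+1},\qquad p^m=-L_0u^m=ms^2\sum_\pm\pm\frac{\cos(m\theta_1\pm\theta_2)}{m^2\pm m+1}.
$$
Since $|mk_1\pm k_2|^2=m^2\pm m+1$, we have $\Delta u^m=-s^2\cos m\theta_1\cos\theta_2$. We choose
$$
Y_1=k_1^\perp\sin\theta_1+k_2^\perp\sin\theta_2,\quad\text{so that}\quad\cof\nabla Y_1=-\sum_i\cos\theta_i\,k_i\otimes k_i^\perp.
$$
As $k_2^\perp\cdot\nabla=-s\partial_{\theta_1}$, we get $k_1^\perp\cdot(\cof\nabla Y_1)\nabla p^m=s^2\cos\theta_2\,\partial_{\theta_1}p^m$. The average of this function in $\theta_2$ is
\begin{equation}\label{int}
m\kappa_m\sin m\theta_1,\qquad\kappa_m=\frac{s^4m^2}{m^4+m^2+1}.
\end{equation}
Thus $\kappa_1=\frac3{16}=\kappa$ and $\kappa_2=\frac3{28}$. The same formula holds with the indices $1$ and $2$ of the waves exchanged.

\emph{Order two.} Here $f_2=0$ and $d_2=-s^2\cos\theta_1\cos\theta_2$. We take
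$$
p_2=p^1,\qquad Y_2=\nabla u^1+\tfrac12\alpha_1k_1^\perp\sin2\theta_1+\tfrac12\alpha_2k_2^\perp\sin2\theta_2,
$$
with constants $\alpha_1,\alpha_2$ to be chosen.

\emph{Order three.} The field $f_3=-L_2Y_1-(\cof\nabla Y_1)\nabla p_2$ does not depend on the $\alpha_i$. Up to signs, it contains only the modes $(1,0)$, $(0,1)$, $(2,1)$ and $(1,2)$. The solvability conditions hold by (\ref{int}), because $\kappa=\kappa_1$. The function $d_3$ contains only the same modes, since parallel shears do not contribute to the determinant. The part of $d_3$ which depends on the $\alpha_i$ is
$$-s^2(\alpha_1\cos2\theta_1\cos\theta_2+\alpha_2\cos\theta_1\cos2\theta_2).$$
So the corresponding part of $p_3$ is $\alpha_1p^2(\theta_1,\theta_2)+\alpha_2p^2(\theta_2,\theta_1)$.

\emph{Order four.} Now $f_4=-L_2Y_2-(\cof\nabla Y_1)\nabla p_3-(\cof\nabla Y_2)\nabla p_2$. Its only modes on the axes are $(\pm2,0)$ and $(0,\pm2)$. As $f_4$ is odd, the $\theta_2$--average of $k_1^\perp\cdot f_4$ is a multiple of $\sin2\theta_1$. The coefficient does not depend on $\alpha_2$, and $\alpha_1$ enters it only through the first two terms of $f_4$. By (\ref{int}) it equals
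$$
\text{const}+2(\kappa-\kappa_2)\alpha_1=\text{const}+\tfrac9{56}\alpha_1.
$$
We choose $\alpha_1$ to make it vanish, and $\alpha_2$ in the same way. This proves (\ref{lag}).

\emph{The mean stress.} Since $k_1+k_2=\sqrt3\,b$ and $k_1-k_2=n$,
$$
\nabla u^1=-\tfrac38\big(\tfrac1{\sqrt3}b\sin(\theta_1+\theta_2)+n\sin(\theta_1-\theta_2)\big).
$$
The operator $L_0$ is symmetric, and it annihilates $Y_1$ and $Y_2-\nabla u^1$. Hence, up to $O(a^5)$,
\begin{align}
-\langle Y\otimes LY\rangle&=a^4\big(-\langle\nabla u^1\otimes L_0\nabla u^1\rangle+\kappa\langle Y_1\otimes Y_1\rangle\big)\nonumber\\
&=a^4\big(\tfrac3{64}b\otimes b-\tfrac9{64}n\otimes n+\tfrac3{64}b\otimes b+\tfrac9{64}n\otimes n\big)\nonumber\\
&=\tfrac3{32}a^4\,b\otimes b.\label{mean}
\end{align}

\emph{Conclusion.} Suppose that the time one flow of $J\nabla\sum_{i<j}a^ih_i$ agrees with $y+Y$ up to $O(a^j)$, where $j\leq4$. The coefficient of $a^j$ in the difference has mean zero, and it is divergence free by (\ref{lag}). So it is removed by adding a term $a^jh_j$. This defines $H_a=\sum_{j=1}^4a^jh_j$, and (\ref{lag}) and (\ref{mean}) remain true for $Y=\phi-y$. Since $\phi$ preserves volume,
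$$
\nabla\cdot\phi_\#A=q(LY)\circ\phi^{-1},\qquad\langle\phi_\#A-A\rangle=-q\langle Y\otimes LY\rangle.
$$
Put $\pi_a=p\circ\phi^{-1}$. By (\ref{lag}), $(LY)\circ\phi^{-1}+\nabla\pi_a=\Delta z$ with $z$ periodic and $O(a^5)$. Then (\ref{cell}) holds with
$$
a^5E_a=2Dz-(\nabla\cdot z)\Id-\langle Y\otimes LY\rangle-\tfrac3{32}a^4\,b\otimes b.
$$
\end{proof}

\section{Local results}\label{S5}
\subsection{Smooth backgrounds}\label{S51}
A \emph{stress} is a continuous symmetric matrix field with compact support in $I\times\T$. Given $\eta>0$, we say that a modification $\Phi$ \emph{produces} the stress $S$ if $U'=\Phi_*U$ satisfies
$$
\cN(U')-\cN(U)=\PP\nabla\cdot(S+E),\qquad\|E\|_\infty+\|\Phi-\mathrm{id}\|_\infty+\|v'-v\|_{H^{-1}}\leq\eta
$$
for all $t$, with some stress $E$. Stresses and errors add under composition, and multiples of $\Id$ can be ignored. Each statement of this subsection holds for every $\eta>0$, and the constants $C,\delta_0,\delta_1$ depend only on $N$.

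\begin{lem}\label{L51}
There is $\delta_1>0$ with the following property. Let $\rho\in C_c(I\times B)$ satisfy $0\leq\rho\leq\delta|F|^2$, where $0<\delta\leq\delta_1$. Suppose that the vectors (\ref{kk}) satisfy $F^\top k_1\cdot F^\top k_2\geq|F|^2/(8N)$ wherever $\rho>0$. Then some modification produces $-\rho\,b\otimes b+S_1$, where
$$
|S_1|\leq C\delta^{1/4}\rho,\quad|U'-U|\leq C|F|^{1/2}\rho^{1/4}+\eta,\quad|\nabla\Phi-\Id|\leq C\delta^{1/4}.
$$
\end{lem}
\begin{proof}
On the open set $\{\rho>0\}$, the numbers $|F^\top k_i|$ are comparable to $|F|$. There the function
$$q_0=-|F^\top k_1||F^\top k_2|-F^\top k_1\cdot F^\top k_2$$
is smooth and comparable to $-|F|^2$. After decreasing $\rho$ by an arbitrarily small amount, we may assume that $\rho=\frac3{32}|q_0|a_0^4$, with $a_0\geq0$ smooth and compactly supported in this set. Fix a smooth $1$--periodic $\chi\geq0$ which vanishes near the integers and has $\int_0^1\chi^4=1$. Put $a=a_0\chi(t/\tau)$, so that $a\leq C\delta^{1/4}$.

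If $\delta_1$ is small, the implicit function theorem solves
$$
\omega_i^2=|F^\top k_i|^2+\tfrac3{16}a^2q\quad(i=1,2),\qquad q=\omega_1\omega_2-F^\top k_1\cdot F^\top k_2,
$$
with $\omega_1$ near $|F^\top k_1|$, $\omega_2$ near $-|F^\top k_2|$ and $q=q_0(1+O(a^2))$. The bounds are uniform by homogeneity in $F$. Choose a slow field $c$ with $(v-c)\cdot k_i=\omega_i$ near the support of $a_0$. There the matrix $A$ of Lemma \ref{L32} satisfies (\ref{disp}). Define the symbol $H=H_a(y_j)$ for $j\tau\leq t\leq(j+1)\tau$. By Proposition \ref{P41} and Lemma \ref{L31},
$$
\nabla\cdot[\phi_\#A-A]\sim\nabla\cdot\big(-\chi(t/\tau)^4\rho\,b\otimes b+S_1\big),\qquad|S_1|\leq C|F|^2a^5.
$$

It remains to correct the factor $\chi^4$. Let $\Gamma$ be periodic with $\Gamma''=1-\chi^4$, and put $f=-\PP\nabla\cdot(\rho\,b\otimes b)$. Let $\Phi^0$ be the time one flow of $\tau^2\Gamma(t/\tau)f$. Then $U^0=\Phi^0_*U$ equals $U+(\tau\Gamma'(t/\tau)f,0)$ up to $\tau^2$ times a slow function. Hence
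$$\cN(U^0)-\cN(U)\sim(1-\chi(t/\tau)^4)f.$$
Now apply Lemma \ref{L32} to the slow pair $U^0$, with the above $c$ and $H$. This changes $A$ only by an element of $\tau\cS$. For small $\tau$ the composite modification produces the required stress. The bounds follow from (\ref{lead}), because $\nabla\phi-\Id=O(a)$ acts on $v-c$ only through $\omega_1$ and $\omega_2$.
\end{proof}

\begin{prop}\label{P51}
There is $\delta_0>0$ such that every stress with $|S|\leq\delta_0|F|^2$ is produced by a modification with $|\nabla\Phi|\leq C$ and $|U'-U|\leq C|F|^{1/2}|S|^{1/4}+\eta$.
\end{prop}
\begin{proof}
Call an orthonormal pair $(b,n)$ \emph{good} for a matrix $F\neq0$ if
$$
F^\top k_1\cdot F^\top k_2=\tfrac34|F^\top b|^2-\tfrac14|F^\top n|^2>|F|^2/(4N).
$$
There is an orthonormal basis $(b_i)$ in which $FF^\top$ has constant diagonal. All pairs $(b_i,b_j)$ with $i\neq j$ are good, and so are the nearby pairs. Suppose that $M$ is symmetric and traceless, with $Mb\cdot b\geq0$ for every good pair. Then $Mb_i\cdot b_i=0$ for all $i$. Each $b_i$ is a local minimum of this quadratic form, so $Mb_i=0$ and $M=0$. By separation, $\pm\Id$ and the matrices $-b\otimes b$ from good pairs generate all symmetric matrices as a convex cone. Finitely many pairs suffice, and they remain good for nearby $F$. Partitions of unity in $F/|F|$ and in $x$ now give
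$$
S=\pi\,\Id-\sum_{l=1}^{l_0}\rho_l\,b^l\otimes b^l,\qquad0\leq\rho_l\leq C|S|,\quad l_0\leq C.
$$
Each $\rho_l$ is continuous and supported in a coordinate ball, and the constant pair $(b^l,n^l)$ is good wherever $\rho_l>0$.

Let $\delta\leq\delta_0$ be such that $|S|\leq\delta|F|^2$. After a small truncation of $S$, we may assume that $|F|$ is bounded below on its support. Apply Lemma \ref{L51} to the $l_0$ terms in succession. On the support of $S$ the relative change of $F$ is at most $C\delta^{1/4}$, so the hypotheses persist if $\delta_0$ is small. We produce $S+S_1$ with $|S_1|\leq|S|/16$, and $\frac12|F|\leq|F'|\leq2|F|$ on the support of $S$.

Repeat this with $U'$ and $-S_1$. At each repetition $\delta$ is divided by $4$, and $|F|^{1/2}|S|^{1/4}$ is divided by at least $\sqrt2$. So the bounds can be summed. After finitely many repetitions the remaining stress is as small as we wish.
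\end{proof}

To produce a large stress, we first make $F$ large with a single shear wave.

\begin{lem}\label{L52}
Let $b,n$ be orthonormal and $\beta\in C_c^\infty(I\times B)$. Suppose that $F^\top n\neq0$ on the support of $\beta$, and put $\nu=F^\top n/|F^\top n|$. For small $\tau$ there is a modification which produces the stress $0$, with
$$
U'\in U+[\beta w](b,\,b\otimes\nu)+\tau[\cS],\qquad|\nabla\Phi|\leq C\big(1+\sup|\beta|/|F^\top n|\big).
$$
Here $w$ depends on $y$ only through $n\cdot y$, and $|w|\leq2$, $\langle w\rangle=0$, $\langle w^2\rangle=1$.
\end{lem}
\begin{proof}
Use Section \ref{S3} with $k_1=n$, $k_2=b=Jn$, and $(v-c)\cdot n=|F^\top n|$ near the support of $\beta$. Choose $\chi_1\in C_c^\infty(-1,1)$ with $\sum_j\chi_1(\cdot-j)^2=1$. Let $m_j=1$ for odd $j$ and $m_j=2$ for even $j$, and put
$$
w=\sqrt2\sum_j\chi_1(t/\tau-j)\cos(m_j\,n\cdot y_j),\qquad H=\frac{\beta}{|F^\top n|}\,\partial_{\theta_1}^{-2}w.
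$$
The flow $\phi$ is a shear, with $\nabla\phi=\Id+\beta w\,b\otimes n/|F^\top n|$. Since $An\cdot n=0$,
$$\phi_\#A-A=\frac{\beta w}{|F^\top n|}(b\otimes An+An\otimes b).$$
This matrix has mean zero and annihilates $n$, so its divergence in $y$ vanishes. Apply Lemmas \ref{L31} and \ref{L32}.
\end{proof}

\begin{prop}\label{P52}
Let $S$ be a stress. Suppose that $F$ is invertible on its support, with $|S||F^{-1}|^2\leq\Lambda$ there. Then $S$ is produced by a modification with
$$
|U'-U|^2\leq C(|S|+|F||S|^{1/2})+\eta,\qquad|\nabla\Phi|\leq L(N,\Lambda).
$$
\end{prop}
\begin{proof}
The matrices $b\otimes b$, with $b=e_i$ or $b=(e_i+e_j)/\sqrt2$, $i<j$, form a basis of the symmetric matrices. So $S$ is a sum of at most $C$ terms $\pm\rho\,b\otimes b$, each supported in a coordinate ball, with $0\leq\rho\leq C|S|$.

Consider one term. Decreasing $\rho$ slightly, we assume that $\rho=\delta_0\beta^2$ with $\beta$ smooth. Apply Lemma \ref{L52} with any unit vector $n\perp b$, and put
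$$
z=\frac{|F+\beta w\,b\otimes\nu|^2}{|F|^2+\beta^2},\qquad S'=\pm[\rho z]\,b\otimes b.
$$
Then $0\leq z\leq5$, $\langle z\rangle=1$ and $b\cdot\nabla_yz=0$. By Lemma \ref{L31}, $\nabla\cdot S'\sim\pm\nabla\cdot(\rho\,b\otimes b)$. Moreover $|S'|\leq\delta_0|F'|^2+o(1)$. Fix a small $\tau$, truncate $S'$ to remove the $o(1)$, and apply Proposition \ref{P51} to $U'$.

The two modifications together produce $\pm\rho\,b\otimes b$. They change $U$ by at most $C|\beta|+C(|F|+|\beta|)^{1/2}\rho^{1/4}$, up to an arbitrarily small error. The gradient of their composition is bounded in terms of $\Lambda$, and so is its inverse, since the determinant is one. As the composition is arbitrarily close to the identity, the hypothesis holds for the new $F$ with a constant depending only on $N$ and $\Lambda$. The new $F$ is also bounded by $C(|F|+|S|^{1/2})$, up to a small error. We can therefore treat the remaining terms in turn.
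\end{proof}

\subsection{Backgrounds of finite energy}
\begin{defn}
An \emph{approximate solution} on an open interval $\cJ$ consists of $U\in C(\cJ;\cH)$ and a symmetric $R\in C(\cJ;L^1)$, such that $v$ is smooth, $(\ref{E})_3$ holds, and
$$v_t+\PP\nabla\cdot(Q(U)-R)=0.$$
It is \emph{regular} if $F$ is smooth and $R$ is continuous. Its \emph{cost} is
$$\cC(t)=\int\big(|R|+|F||R|^{1/2}\big)dx.$$
\end{defn}
The cost is subadditive in $R$, and continuous in $(F,R)\in L^2\times L^1$.

\begin{prop}\label{P53}
Let $(U,R)$ be an approximate solution on $\cJ$. Let $I\Subset\cJ$, $\zeta\in C_c(I;[0,1])$, $h\in C_c(I;[0,\infty))$ and $\eta>0$. There is an approximate solution $(U',R')$, equal to $(U,R)$ outside $I$, such that for all $t$
\begin{gather*}
\|R'-(1-\zeta)R\|_1+\|U'-U\|_{H^{-N-1}}\leq\eta,\\
|\cE(U')-\cE(U)-h|\leq C_1\cC+\eta,\qquad\|U'-U\|_2^2\leq C_1(\cC+h)+\eta.
\end{gather*}
Here $C_1$ depends only on $N$. If $(U,R)$ is regular, so is $(U',R')$, and pointwise
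\begin{equation}\label{sup}
|R'-(1-\zeta)R|\leq\eta,\qquad|U'-U|^2\leq C_1(|R|+|F||R|^{1/2}+h)+\eta.
\end{equation}
\end{prop}
\begin{proof}
We take $U'=\Phi_*U$, so that Lemma \ref{L21} gives the constraints and $(\ref{E})_3$. We start with two observations.

First, let $G$ be a smooth approximation of $F$ in $C(\bar I;L^2)$, and suppose that $|\nabla\Phi|\leq L$. Replacing $F$ by $G$ changes $\Phi_*U-U$ in $L^2$, and $Q(\Phi_*U)-Q(U)$ in $L^1$, by $O(L^2\|F-G\|_2)$. So we may construct $\Phi$ from $(v,G)$, provided that $L$ does not depend on $G$.

Second, since $\nabla\cdot F_j=0$, every test field $\varphi$ satisfies
$$
\int(F_j'-F_j)\cdot\varphi=\int(\nabla\Phi\,F_j)\cdot(\varphi\circ\Phi-\varphi)-\int(\Phi-x)\cdot(\nabla\varphi\,F_j).
$$
So the modifications of Section \ref{S51} make $U'-U$ arbitrarily small in $H^{-N-1}$, while it stays bounded in $L^2$. As $U(\bar I)$ is compact in $L^2$, the difference $\cE(U')-\cE(U)$ is then uniformly close to $\frac12\|U'-U\|_2^2$.

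For a large $M$, let $0\leq\psi\leq1$ be a smooth function with compact support in the invertible matrices, equal to one near $\{\det F=1,\ |F|\leq M\}$. The set where $\psi(G(t))\neq1$ has uniformly small measure if $M$ is large and $G$ is close to $F$.

Suppose that $h=0$. Choose a smooth stress $S_0$ close to $-\zeta R$ in $C(\bar I;L^1)$, then $M$, and then $G$. Apply Proposition \ref{P52} to $(v,G)$ and $S=\psi(G)S_0$. The constant $\Lambda$ depends only on $S_0$ and $\psi$, so $L$ does not depend on $G$. The two observations give the assertions.

Suppose that $\zeta=0$. Fix $\varphi_0\in C_c^\infty(B)$ with $\|\varphi_0\|_2=1$, and choose $h_1\in C_c^\infty(I)$ uniformly close to $\sqrt h$. Apply Lemma \ref{L52} to $(v,G)$ with $\beta=h_1\varphi_0\psi(G)$. Again $L$ does not depend on $G$. By Lemma \ref{L31}, $\frac12\|U'-U\|_2^2$ is close to $\int\beta^2dx$, hence to $h$. So in this case $|\cE(U')-\cE(U)-h|\leq\eta$.

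In general we perform the two operations in succession. In the regular case we take $G=F$, $\psi(G)=1$ and $S=-\zeta R$, which gives (\ref{sup}).
\end{proof}

\section{Global existence and non-uniqueness}\label{S6}
\subsection{Global approximate solutions}
\begin{prop}\label{P61}
Let $U_0\in\cH$ and $0<\delta\leq1$. There are a function $0<\gamma\leq\delta$ with $\gamma(0+)=0$ and a $\gamma$--solution on $[0,\infty)$ such that
\begin{equation}\label{lip}
\int_0^t\|Dv\|_\infty\leq1+\delta^{-1}\big(\cE_0-\cE(U(t))\big)\quad\text{for all }t.
\end{equation}
\end{prop}
\begin{proof}
Let $X_k$ be the space of divergence free trigonometric polynomials of degree at most $k$. Near each point of $X_k$, duality gives a fixed smooth symmetric field $\Sigma$ with
$$
\|\Sigma\|_1\leq1,\qquad\int\Sigma:Dv\,dx\geq(\|Dv\|_\infty-1/k)_+.
$$
(Take $\Sigma=0$ where $\|Dv\|_\infty<1/k$.) A partition of unity on $X_k$ gives a smooth map $v\mapsto\Sigma_k(v)$ with the same properties. Let $P_k$ be the truncation of $\PP$, and let $v^k(0)$ be the Fourier partial sum of $v_0$. For a measurable $0\leq\gamma\leq1$, we solve
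$$
v^k_t+P_k\nabla\cdot\big(Q(U^k)-\gamma\Sigma_k(v^k)\big)=0,\qquad U^k=(v^k,F[v^k]).
$$
Together with $\partial_t\Psi=v^k\circ\Psi$, this is a locally Lipschitz differential equation for $(v^k,\Psi-\mathrm{id})$ in $X_k\times C^1$. Indeed, the elastic term tested against $\varphi\in X_k$ is $\int\nabla\Psi F_0F_0^\top\nabla\Psi^\top:(\nabla\varphi\circ\Psi)$. By (\ref{Fen}),
\begin{equation}\label{gal}
\cE(U^k(t))+\int_0^t\gamma(\|Dv^k\|_\infty-1/k)_+\leq\cE(U^k(0))\leq\cE_0.
\end{equation}
Thus the solution is global.

The $U^k$ are bounded in $L^2$ and Lipschitz with values in $H^{-N-1}$, uniformly in $k$ and $\gamma$. The data $U^k(0)$ lie in a compact subset of $L^2$. Hence
$$
\cE(U^k(0))-\cE(U^k(t))\leq\int U^k(0)\cdot(U^k(0)-U^k(t))\,dx\leq\omega(t),
$$
where $\omega(0+)=0$ and $\omega$ is independent of $k$ and $\gamma$. Choose $t_j\downarrow0$ with $\omega(t_j)\leq4^{-j}\delta$, $j\geq1$. Put $\gamma=2^{-j}\delta$ on $(t_{j+1},t_j]$ and $\gamma=\delta$ on $(t_1,\infty)$. Then (\ref{gal}) gives
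$$\int_0^{t_1}(\|Dv^k\|_\infty-1/k)_+\leq\sum_{j\geq1}2^{-j}=1,$$
and it bounds the integral over $(t_1,\infty)$ by $\cE_0/\delta$. Lemma \ref{L23} and a diagonal argument give a $\gamma$--solution with $\int_0^{t_1}\|Dv\|_\infty\leq1$. Its energy identity gives (\ref{lip}).
\end{proof}

\begin{prop}\label{P62}
Let $U$ be a $\gamma$--solution on $[0,\infty)$, with $\gamma\leq\delta$ and $\gamma(0+)=0$. There is an approximate solution $(\tilde U,R)$ on $(0,\infty)$ with
$$
\tilde U(0+)=U_0,\quad|\cE(\tilde U)-\cE(U)|\leq\delta,\quad\cC\leq C_2\delta,\quad\cC(0+)=0,
$$
where $C_2$ depends only on $N$. If $U$ is smooth and $\gamma=0$ near $t=0$, then $(\tilde U,R)$ is regular and equals $(U,0)$ near $t=0$.
\end{prop}
\begin{proof}
Let $(\chi_j)_{j\in\mathbb{Z}}$ be a smooth dyadic partition of unity on $(0,\infty)$. Let $\varrho_j$ be space--time mollifiers, and put
$$\tilde v=\sum_j\chi_j\,\varrho_j*v,\qquad\tilde U=(\tilde v,F[\tilde v]).$$
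Then $\tilde U$ is an approximate solution with
$$
R=\sum_j\chi_j\,\varrho_j*\sigma+Q(\tilde U)-\sum_j\chi_j\,\varrho_j*Q(U)+\cR\sum_j\chi_j'(\varrho_j*v-v).
$$
If the radii are small enough, then $\int\|D\tilde v\|_\infty\leq\int\|Dv\|_\infty+1$, $\tilde v(0+)=v_0$, and $\tilde v-v$ is as small as we wish in $L^\infty L^2\cap L^1H^1$. By Lemma \ref{L22}, $\tilde U-U$ is uniformly small in $L^2$. We can also make the last term of $R$ uniformly small in $L^2$, with limit zero at $t=0$. Thus $\|R\|_1\leq2\delta$, and $\|R(t)\|_1\to0$ as $t\to0$. In the smooth case we do not mollify the pieces near $t=0$. Then $\tilde U$ is smooth, and so is $R$, because $\sum\chi_j'=0$.

We now concentrate $R$, without changing $\PP\nabla\cdot R$, to make the cost linear in $\delta$. Approximate $\chi_jR$ in $C_tL^1$ by a smooth field $S=\sum_l\rho_l\,b^l\otimes b^l$, supported in time in the support of $\chi_j$. Here $b^l\otimes b^l$ is the basis used in Proposition \ref{P52}. Choose nonzero integer vectors $n^l\perp b^l$, and a smooth $1$--periodic function $z\geq0$ of mean one whose support has small measure. Put
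$$
S^\lambda=\sum_l\rho_l\,z(\lambda n^l\cdot x)\,b^l\otimes b^l,\qquad\lambda\in\mathbb{N}.
$$
The field $\nabla\cdot(S-S^\lambda)=\sum_l(1-z(\lambda n^l\cdot x))(b^l\cdot\nabla\rho_l)b^l$ tends to zero in $H^{-1}$ as $\lambda\to\infty$, uniformly in $t$. Replace $\chi_jR$ by
$$S^\lambda+(\chi_jR-S)+\cR\nabla\cdot(S-S^\lambda).$$
We have $\|S^\lambda\|_1\leq C\|S\|_1+o(1)$. The support of $S^\lambda(t)$ has small measure, and $|\tilde F(t)|^2$ is uniformly integrable on compact time intervals. So $\int|\tilde F||S^\lambda|^{1/2}$ is small, by the Cauchy--Schwarz inequality. The new piece therefore has cost at most $C\chi_j\|R\|_1+2^{-|j|}\delta$. We leave the vanishing pieces unchanged and sum in $j$.
\end{proof}

\subsection{The iteration}
Given an approximate solution and a continuous function $e(t)>\cE(U(t))$, define
$$g=e-\cE(U),\qquad r=\cC/g.$$
Suppose that $r\leq r_0:=1/(8C_1)$ on $\bar I$. Apply Proposition \ref{P53} with $h=\zeta g/2$ and a sufficiently small error. We call this a \emph{step} with cutoff $\zeta$. For any prescribed $\eta>0$ we obtain, on $\bar I$,
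\begin{equation}\label{step}
\tfrac14g\leq g'\leq(\tfrac54-\tfrac12\zeta)g,\quad\|U'-U\|_2^2\leq Cg,\quad r'\leq C_3\sqrt{(1-\zeta)r}+\eta.
\end{equation}
For the last bound, note that $\cC'\leq(1-\zeta)^{1/2}(\cC+\|F'-F\|_2\,\cC^{1/2})$ up to an arbitrarily small error. Fix $0<r_1\leq r_0$ and $0<r_2\leq r_1/2$ with
$$C_3\sqrt{r_1}<r_0,\qquad C_3\sqrt{r_2}<r_1/2.$$

\begin{prop}\label{P63}
Let $(U,R)$ be an approximate solution on $(0,\infty)$ with $U(0+)=U_0$. Suppose that $g>0$, $g(0+)=0$ and $r\leq r_1$. Then there are infinitely many global weak solutions with datum $U_0$ and energy $e(t)$. If in addition $(U,R)$ is regular, $U$ is smooth up to $t=0$ and $R=0$ near $t=0$, then they can be taken continuous and satisfying (\ref{flow}).
\end{prop}
\begin{proof}
Let $I_1\Subset I_2\Subset\cdots$ be bounded open intervals which exhaust $(0,\infty)$. Perform successive steps with cutoffs $\zeta_j\in C_c(I_j)$, where $\zeta_j=1$ on $\bar I_{j-1}$, and with small errors $\eta_j\leq16^{-j}$. Before step $j$, nothing has been changed outside $I_{j-1}$. After it, (\ref{step}) gives $r\leq\eta_j$ on $I_{j-1}$, and $r\leq C_3\sqrt{r_1}+\eta_j\leq r_0$ on the rest of $\bar I_j$. So the process continues, and gives a sequence $(U_j,R_j)$ with gaps $g_j$.

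Let $l=l(t)$ be the first index with $t\in I_l$. Then $g_j(t)\leq\frac54(\frac34)^{j-l}g(t)$ for $j\geq l$, and $\|R_j(t)\|_1\leq\eta_j$ for $j>l$. By (\ref{step}), $U_j$ converges in $L^2$, locally uniformly in $t$, to a solution $U_\infty$ with energy $e$. Moreover $\|U_\infty-U\|_2^2\leq Cg$, so $U_\infty(0+)=U_0$.

We have $\|U_\infty-U\|_{H^{-N-1}}\leq\sum\eta_j$, which is as small as we like. On the other hand $U_\infty\neq U$, because $g>0$. Hence there are infinitely many such solutions.

In the regular case, (\ref{sup}) gives
$$
\|U_j-U_{j-1}\|_\infty\leq C2^{-j}(1+\|U_{j-1}\|_\infty)+Cg_{j-1}^{1/2}
$$
for $j\geq l+2$, and for all $j\geq l$ at times when $R(t)=0$. So the convergence is locally uniform. For small $t$ we get $\|U_j(t)-U(t)\|_\infty\leq C(2^{-l(t)}+g(t)^{1/2})$, which tends to zero with $t$. Thus $U_j\to U_\infty$ uniformly on each $[0,T]\times\T$. The flows of the smooth pairs $U_j$ satisfy (\ref{flow}), so they and their inverses are equi-Lipschitz on these sets. A subsequence converges locally uniformly, and by (\ref{flow}) it converges in $C^1$.
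\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{T1}]
Starting from $U_0$, try to construct a $0$--solution on successive intervals of length $\varepsilon$. If this never fails, we obtain a global weak solution with constant energy. Otherwise we reach a state of energy $\cE_0$ from which there is no $0$--solution on an interval of length $\varepsilon$. It suffices to treat that state, so we assume that it is $U_0$.

Let $U^\delta$ be given by Proposition \ref{P61}. We claim that
\begin{equation}\label{gain}
\delta^{-1}\big(\cE_0-\cE(U^\delta(\varepsilon))\big)\to\infty\quad\text{as }\delta\to0.
\end{equation}
If not, (\ref{lip}) bounds $\int_0^\varepsilon\|Dv^\delta\|_\infty$ along a sequence. Lemma \ref{L23} with $\gamma=0$ then gives a $0$--solution on $[0,\varepsilon]$, which is a contradiction.

Let $(\tilde U,R)$ be obtained from $U^\delta$ by Proposition \ref{P62}, and put
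\begin{equation}\label{prof}
e(t)=\max\big\{\cE_0,\ \cE(\tilde U(t))+\cC(t)/r_1+\min(t,\delta)\big\}.
\end{equation}
Then $g>0$, $g(0+)=0$, $r\leq r_1$ and $\cE_0\leq e\leq\cE_0+(2+C_2/r_1)\delta$. The energy of $U^\delta$ is nonincreasing. So (\ref{gain}) shows that $e(t)=\cE_0$ for all $t\geq\varepsilon$, if $\delta$ is small. Proposition \ref{P63} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By the classical energy method, a smooth datum has a smooth solution on some interval $[0,t_1]$, $t_1>0$. Continue it from $t_1$ by Proposition \ref{P61}, with $\delta$ small. Proposition \ref{P62} gives a regular approximate solution which is exact near $t=0$. Apply Proposition \ref{P63} with the profile (\ref{prof}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $U_0\in\cH$ and $0<\delta\leq1$. Take $(\tilde U,R)$ from Propositions \ref{P61} and \ref{P62}, and let $e$ be the constant $\cE_0+(2+C_2/r_2)\delta$. Then $g\geq\delta$ and $r\leq r_2$. Choose $t_0>0$ so small that $\|\tilde U-U_0\|_2^2+g\leq C\delta$ on $(0,2t_0]$.

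Put $I_j=\{|t-t_0|<2^{-j}t_0\}$, $j\geq1$. Perform successive steps with cutoffs $\zeta_j\in C_c(I_j)$, where $\zeta_j=1$ on $\bar I_{j+1}$. By (\ref{step}) and induction, after step $j$ we have $r\leq r_1/2$ everywhere, and
$$r\leq r_2,\qquad g\leq C(\tfrac34)^j\delta\qquad\text{on }\bar I_{j+1}.$$
The sequence converges in $L^2$, uniformly in $t$, to a function $U^*$ with
$$\cE(U^*(t_0))=e,\qquad\|U^*(t_0)-U_0\|_2^2\leq C\delta.$$
Each compact subset of $(t_0,\infty)$ is affected by finitely many steps. So $U^*$ is an approximate solution on $(t_0,\infty)$ with $r\leq r_1/2$. Its gap $g^*$ satisfies $g^*(t_0+)=0$, and $\inf_{[t,\infty)}g^*>0$ for $t>t_0$.

After a translation in time, Proposition \ref{P63} gives infinitely many solutions with datum $U^*(t_0)$ and constant energy $e$. It also applies to the strictly decreasing profile
$$
e-\frac12\int_{t_0}^t\exp(-s)\inf_{[s,\infty)}g^*\,ds,
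$$
whose gap is at least $g^*/2$. Since $\delta$ is arbitrary, the data $U^*(t_0)$ are dense in $\cH$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} L. Andersson, L. Kapitanski, Cauchy problem for incompressible neo-Hookean materials, arXiv:2111.03955.
\bibitem{Ball} J. M. Ball, Some open problems in elasticity, in \emph{Geometry, Mechanics, and Dynamics}, Springer, 2002.
\bibitem{CL} K. Chen, J. Liu, Weak solutions of the three-dimensional hypoviscous elastodynamics with finite kinetic energy, arXiv:2104.11872.
\bibitem{ChL} A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, Invent. Math. 229 (2022).
\bibitem{DS1} C. De Lellis, L. Sz\'ekelyhidi, On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{DS2} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, Invent. Math. 193 (2013).
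\bibitem{DW} J. Demmel, E. Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.
\bibitem{Ebin} D. G. Ebin, Global solutions of the equations of elastodynamics of incompressible neo-Hookean materials, Proc. Natl. Acad. Sci. USA 90 (1993).
\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, H\"older continuous dissipative solutions of ideal MHD with nonzero helicity, arXiv:2507.23749.
\bibitem{GS} M. Giardi, L. Sz\'ekelyhidi, Onsager's conjecture for ideal magnetohydrodynamics, arXiv:2609.19506.
\bibitem{HL} X. Hu, F. Lin, Global solutions of two dimensional incompressible viscoelastic flows with discontinuous initial data, arXiv:1312.6749.
\bibitem{Lei} Z. Lei, Global well-posedness of incompressible elastodynamics in two dimensions, Comm. Pure Appl. Math. 69 (2016).
\bibitem{LeiLZ} Z. Lei, C. Liu, Y. Zhou, Global solutions for incompressible viscoelastic fluids, Arch. Ration. Mech. Anal. 188 (2008).
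\bibitem{LLZ} F. Lin, C. Liu, P. Zhang, On hydrodynamics of viscoelastic fluids, Comm. Pure Appl. Math. 58 (2005).
\bibitem{MQ1} S. Mao, P. Qu, Non-uniqueness for the nonlinear dynamical Lam\'e system, arXiv:2502.07385.
\bibitem{MQ2} S. Mao, P. Qu, The null condition in elastodynamics leads to non-uniqueness, arXiv:2502.07521.
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
\bibitem{Qian} J. Qian, Well-posedness in critical spaces for incompressible viscoelastic fluid system, Nonlinear Anal. 72 (2010).
\bibitem{ST} T. C. Sideris, B. Thomases, Global existence for three-dimensional incompressible isotropic elastodynamics, Comm. Pure Appl. Math. 60 (2007).
\bibitem{SW} L. Sz\'ekelyhidi, E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{Wang} X. Wang, Global existence for the 2D incompressible isotropic elastodynamics for small initial data, Ann. Henri Poincar\'e 18 (2017).
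\bibitem{WXYY} Y. Wang, Z. Xin, J. Yang, Y. Yuan, Global well-posedness of incompressible viscoelastic flows with large velocity oscillations, arXiv:2611.38907.
\bibitem{W} E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\bibitem{HZ} H. Zhang, Local well-posedness for incompressible neo-Hookean elastic equations in almost critical Sobolev spaces, arXiv:2308.07739.
\bibitem{ZF} T. Zhang, D. Fang, Global existence in critical spaces for incompressible viscoelastic fluids, arXiv:1101.5862.
\bibitem{ZZ} Z. Zhang, Y. Zhou, Global well-posedness for incompressible Hookean elastodynamics in the critical Besov spaces, arXiv:2407.19238.
\end{thebibliography}
\end{document}
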